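\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\pf}{\noindent{\bf Proof\ }}

\begin{document}

\title{\bf Driven systems with a singular perturbation, and the asymptotic density of collisions in the spatial planetary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study driven systems whose perturbation is unbounded at one value of the driving coordinate. For most frequencies, the actions stay nearly constant along every orbit which emerges from the singularity. We apply this to Alekseev's question on the density of collision orbits, in the asymptotic form that Guardia, Kaloshin and Zhang proved for the planar circular restricted three--body problem. We settle that form for the full spatial problem, with any number of planets. As the masses $\mu$ of the planets tend to zero, collision orbits become dense in a fixed open set. For three bodies they are $\mu^\theta$--dense for every $\theta<1/12$. Up to a null set, this open set is the largest possible one on the secular time scale.
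\end{abstract}

\tableofcontents

\section{Description of the results}

Let $I$ vary in a ball, $y$ in an interval and $\psi$ in $\T^n$, where $\T=\R/{\mathbb Z}$ and $n\ge2$. For small $\mu>0$, the vector--field
\[
N=\mu\,\partial_y+\omega(I)\,\partial_\psi
\]
fixes the ``actions'' $I$ and moves $y$ monotonically. It is a {\it driven system} in the sense of Chen and Pinzari \cite{CP}. Their idea is that a perturbation of such a system can be integrated along the drift, resonant terms included. The actions are then controlled up to the exit time, with no small denominators and no trapping argument. They apply this near collisions in the averaged three--body problem, with a driving coordinate which measures the distance from the collision set.

We use this setting for orbits which start {\it at} the singularity. Our vector--field is $N+\mu P$, where the $I$--component of $P$ blows up like the inverse square of the distance from $\{y=\psi_1=\psi_2=0\}$. At time $t$ one expects $y\simeq\mu t$, so a passage near $\psi_1=\psi_2=0$ may change $I$ by $\mu/y\simeq1/t$. Summing up to the exit time gives only the useless bound $\log(1/\mu)$. We improve it as follows.

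\medskip\noindent
{\bf Theorem A} {\it Let $P$ be as in Section \ref{setting}, and let $\theta<1/12$. Unless $\omega(I_c)$ lies in a set whose measure tends to $0$ with $\mu$, every solution which emerges from the singular set with actions $I_c$ satisfies $|I(t)-I_c|+|y(t)-\mu t|\le\mu^\theta$ for times of order $1/\mu$.}

\medskip\noindent
The precise statement is Theorem \ref{stab}. The normal form theorems of \cite{CP} do not apply, since $P$ is unbounded and $y$ is slower than the angles. We integrate along the unperturbed motion on successive windows of time, in each of which the lifted angle $\psi_1$ resembles a fast driving coordinate. The resulting estimate holds at all frequencies, resonant or not. The growth of $y$ then allows us to sum the errors.

We now describe the application. A star of mass $1$ has $n\ge2$ planets of masses $\mu m_1,\dots,\mu m_n$, where the $m_i>0$ are arbitrary and fixed. With heliocentric positions $x_i\in\R^3$ and barycentric velocities $v_i\in\R^3$, Newton's equations read
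\begin{equation}\label{newton}
\dot x_i=v_i+\mu\sum_jm_jv_j\,,\qquad
\dot v_i=-\frac{x_i}{|x_i|^3}-\mu\sum_{j\ne i}m_j\frac{x_i-x_j}{|x_i-x_j|^3}\,.
\end{equation}
They are Hamiltonian for the form $\sum m_i\,dv_i\wedge dx_i$, with Hamiltonian $H_0+\mu H_1$, where
\[
H_0=\sum_im_i\Big(\frac{|v_i|^2}2-\frac1{|x_i|}\Big)\,,\qquad
H_1=\frac12\Big|\sum_im_iv_i\Big|^2-\sum_{i<j}\frac{m_im_j}{|x_i-x_j|}\,.
\]
Let ${\mathbb P}$ be the region where all Keplerian energies are negative and all the vectors $c_i=x_i\times v_i$ are nonzero. The torus $\T^n$ acts freely on ${\mathbb P}$ by advancing the mean anomalies. The quotient $\pi:{\mathbb P}\to{\mathbb A}$ is the $5n$--dimensional space of $n$--tuples of oriented ellipses. We embed ${\mathbb A}$ in $\R^{6n}$ by means of the $c_i$ and the eccentricity vectors. We write $\omega_i$ for the inverse of the $i$--th Keplerian period.

Let $\Sigma\subset{\mathbb A}$ be the set of {\it crossings}, that is, of configurations in which two ellipses meet. On ${\mathbb A}\setminus\Sigma$, the $\T^n$--average $\overline H_1$ generates the classical {\it secular vector--field} $S$. It preserves the $\omega_i$ and the image of the Liouville measure. Let $\tau(a)\in(0,\infty]$ be the forward lifetime of the secular orbit of $a$ in ${\mathbb A}\setminus\Sigma$.

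A crossing is {\it simple} if only two ellipses meet, at only one point, with distinct tangent lines. Near a simple crossing, $\Sigma$ is a hypersurface and $S$ extends analytically from each side (Lemma \ref{kink}). We put
\[
\U=\{a:\ \tau(a)<\infty\text{ and the secular orbit of $a$ ends transversally at a simple crossing}\}\,.
\]
This set does not depend on $\mu$.

\medskip\noindent
{\bf Theorem B} {\it Let $n\ge2$ and $m_1,\dots,m_n>0$.
\begin{itemize}
\item[\rm(i)] The set $\U$ is open and not empty. If $n=2$, its closure contains all of $\Sigma$.
\item[\rm(ii)] Let ${\cal K}\subset\pi^{-1}(\U)$ be compact and $0<\theta<\frac1{6n}$. For all sufficiently small $\mu$ and every $z\in{\cal K}$ there is $z'$, with $|z'-z|\le\mu^\theta$, whose solution of \eqref{newton} ends in a collision of two planets. The collision time $t_c$ satisfies $|\mu t_c-\tau(\pi z)|\le\mu^\theta$.
\item[\rm(iii)] For $T>0$, let $\Lambda_T\subset{\mathbb P}$ be the set of limits, along sequences $\mu\to0$, of initial data which lead to a collision before the time $T/\mu$. Then $\Lambda_T$ coincides with $\{z:\ \pi z\in\U,\ \tau(\pi z)<T\}$ up to a set of measure zero.
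\end{itemize}}

\noindent
The proof takes for $y$ the secular time left before the crossing, and for $I$ the crossing configuration which will be reached. In these coordinates, and in reversed time, \eqref{newton} has the form $N+\mu P$.

\medskip
We close this section with earlier work. Collision orbits have measure zero \cite{Saari,DQ}. Alekseev \cite{Al} asked whether they can nevertheless be dense in an open set, a question which is traced back to Siegel in \cite{GKZ}. For fixed masses it is still open (see \cite{Pa}), and we do not answer it. Guardia, Kaloshin and Zhang \cite{GKZ} introduced its asymptotic form. They proved that, in the planar circular restricted three--body problem, collision orbits are $O(\mu^{1/20})$--dense in a fixed open set, and they remarked that the exponent can be brought close to $1/17$. Quasi--periodic motions which pass arbitrarily near collisions are constructed in \cite{CL,Fe,Zh}. For orbits which shadow collisions in restricted problems, see \cite{BM,GLS}.

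The planar result rests on the fact that two coplanar ellipses cross for an open set of configurations, so that collisions are already dense there when $\mu=0$. In space this fails. For $\mu=0$ there is {\it no} collision orbit in $\pi^{-1}(\U)$. The collisions of Theorem B are created by the perturbation, after about $1/\mu$ revolutions and many close encounters. They form a null set, so averaging theorems valid for most initial data say nothing about them.

The secular equations at a crossing were studied by Gronchi and Milani \cite{GM} and by Gronchi and Tardioli \cite{GT}. Their one--sided regularity, and the better behaviour of the distance between the ellipses, come from these papers; we prove the versions we need. Windows given by Dirichlet's theorem are in the spirit of Lochak \cite{Lo}. Lemma \ref{quad} is a singular variant of the Denjoy--Koksma inequality \cite{He}.

\section{A stability theorem for singular driven systems}

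\subsection{The setting}\label{setting}

Let ${\mathbb I}$ be a closed Euclidean ball and ${\mathbb Y}=[-y_-,y_+]$, with $y_\pm>0$. Denote by $\|\cdot\|$ the distance from ${\mathbb Z}$, and put
\[
a=(I,y)\,,\qquad\varphi=(\psi_1,\psi_2)\,,\qquad|\varphi|=\|\psi_1\|+\|\psi_2\|\,,\qquad\varrho=|y|+|\varphi|\,.
\]
On the part of ${\mathbb I}\times{\mathbb Y}\times\T^n$ where $\varrho>0$, we consider the smooth system
\begin{equation}\label{X}
\dot I=\mu P_1\,,\qquad\dot y=\mu+\mu P_2\,,\qquad\dot\psi=\omega(I)+\mu P_3\,.
\end{equation}
Here $\omega$ and $P$ do not depend on $\mu$, and all $\omega_i$ are positive. We put $\alpha=\omega_2/\omega_1$ and $L=\log(1/\mu)$. The letters $C,c$ denote positive constants independent of $\mu$ and of the solution considered. Means are taken over the angles.

We use two classes of functions.
\begin{itemize}
\item For $m=1,2$, the class ${\cal S}_m$ consists of the functions $f(a,\varphi)$, locally Lipschitz for $\varrho>0$, with $|f|\le C\varrho^{-m}$ and $|\nabla f|\le C\varrho^{-m-1}$.
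\item The class ${\cal R}$ consists of finite sums of functions which are smooth on all of ${\mathbb I}\times{\mathbb Y}\times\T^n$, have zero mean, and depend on at most two angles each.
\end{itemize}
Our assumptions are the following.
\begin{itemize}
\item[(A1)] $P_k=P_k^{\rm s}+P_k^{\rm r}$ for $k=1,2$, where $P_k^{\rm r}\in{\cal R}$, $P_1^{\rm s}\in{\cal S}_2$ and $P_2^{\rm s}\in{\cal S}_1$. Both $P_k^{\rm s}$ have zero mean for $y>0$.
\item[(A2)] $|P_3|\le C\varrho^{-2}$, and the first two components of $P_3$ are bounded by $C\varrho^{-1}$.
\item[(A3)] $\partial_I\omega_j\cdot P_1^{\rm s}=0$ for $j\ge3$ and $y>0$. Moreover, \eqref{X} has a first integral of the form $E(I)+O(\mu/\varrho)$, where $E=\sum m_i\omega_i^{2/3}$ and $m_i>0$.
\end{itemize}
By dominated convergence, $P_2^{\rm s}$ has zero mean also for $y=0$.

\subsection{The Stability Theorem}

Fix $0<\varepsilon<1/100$ and put
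\[
h=\mu^{\frac13}\,,\quad t_0=\mu^{-\frac13+4\varepsilon}\,,\quad Q=\mu^{-\frac16+3\varepsilon}\,,\quad\eta=\mu^{\frac16-4\varepsilon}\,,\quad q_*=\mu^{-\frac1{12}+3\varepsilon}\,.
\]
Thus $Q^2/t_0=\eta q_*^2=\mu^{2\varepsilon}$ and $1/Q=\mu^\varepsilon\eta$. We call a frequency vector {\it admissible} if
\begin{itemize}
\item[(N1)] $\|k\alpha\|\ge h$ for all integers $1\le k\le\mu^{-\frac13+3\varepsilon}$;
\item[(N2)] every ratio $\omega_j/\omega_i$, $i\ne j$, is at distance at least $\eta$ from the rationals with denominator at most $q_*$.
\end{itemize}
Let $I_c$ lie in the ball concentric to ${\mathbb I}$ with half its radius, and write $\omega^c=\omega(I_c)$, $\alpha^c=\alpha(I_c)$, $\varphi^c(t)=(\omega_1^c,\omega_2^c)t$. Fix a constant $C_0$. We say that a solution {\it emerges with actions $I_c$} if
\begin{equation}\label{ic}
|I(h)-I_c|+|\varphi(h)-\varphi^c(h)|\le C_0\mu^{2/3}\,,\qquad|y(h)|\le C_0\mu L\,.
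\end{equation}

\begin{theorem}\label{stab}
Assume {\rm(A1)--(A3)}, let $0<T<y_+$, and let $\mu$ be small. If $\omega^c$ is admissible, every solution satisfying \eqref{ic} exists on $[h,T/\mu]$, and there
\[
|I(t)-I_c|+|y(t)-\mu t|\le\frac{CL}{q_*}\,,\qquad|\omega(I(t))-\omega^c|\le\frac{CL}Q\,.
\]
\end{theorem}

\begin{lemma}\label{meas}
In a ball of radius $R\ge1/q_*$, contained in a fixed compact subset of $(0,\infty)^n$, the non--admissible vectors have relative measure $O(\mu^{2\varepsilon})$.
\end{lemma}

\pf Each ratio ranges over an interval of length $O(R)$. In it, (N1) removes a set of measure at most $\sum_k(CRk+2)\,2h/k\le C(R\mu^{3\varepsilon}+hL)$. Rationals with denominator at most $q_*$ are $q_*^{-2}$--separated, so (N2) removes at most $C(1+Rq_*^2)\eta$. Divide by $R$. $\square$

\begin{remark}[Proof of Theorem A]\rm
Apply Theorem \ref{stab} and Lemma \ref{meas} with $\varepsilon$ so small that $\theta<\frac1{12}-3\varepsilon$.
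\end{remark}

\subsection{The Step Lemma}

Suppose that $\varrho\ge b\ge\mu t_0/4$ along a piece of solution. By (A2) we then have $c\le\dot\psi_1\le C$. Since $\varrho\ge(b+\|\psi_1\|)/2$, integration with respect to $\psi_1$ gives
\begin{equation}\label{pass}
\int\varrho^{-1}dt\le CL\,,\qquad\int\varrho^{-2}dt\le C/b\qquad\text{on time intervals of length at most }1\,.
\end{equation}

Now fix a time $s$, a point $\bar a=(\bar I,\bar y)$ with $\bar y\ge0$, and an irreducible fraction $p/q$ with
\begin{equation}\label{dir}
1\le q\le Q\,,\qquad\Big|\alpha(\bar I)-\frac pq\Big|\le\frac1{qQ}\,.
\end{equation}
Such a fraction always exists, by Dirichlet's theorem. The associated {\it window} is $J=[s,s+q/\omega_1(\bar I)]$. On it we consider the closed lines
\[
\varphi^\sigma(t)=\varphi(s)+(0,\sigma)+\omega_1(\bar I)(t-s)\,(1,p/q)\,,\qquad0\le\sigma\le1/q\,.
\]
They foliate $\T^2$, so for every integrable $g$
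\begin{equation}\label{fol}
q\int_0^{1/q}\!\!\int_Jg(\varphi^\sigma(t))\,dt\,d\sigma=|J|\int_{\T^2}g\,.
\end{equation}
The next lemma compares integrals along a solution with integrals along these lines.

\begin{lemma}\label{quad}
Suppose that, on an interval $J'\subset J$, a solution satisfies $\varrho\ge b\ge\mu t_0/4$ and $|a-\bar a|+|\varphi-\varphi^0|\le3/q$. Put
\[
D(f)=q\int_0^{1/q}\!\!\int_{J'}\big|f(a(t),\varphi(t))-f(\bar a,\varphi^\sigma(t))\big|\,dt\,d\sigma\,.
\]
Then $D(f)\le CL$ for $f\in{\cal S}_1$. If moreover $\bar y\ge b$, then $D(f)\le C/b$ for $f\in{\cal S}_2$.
\end{lemma}

\pf Let $f\in{\cal S}_m$ and $\varrho^\sigma=\bar y+|\varphi^\sigma|$. The two arguments of $f$ are at distance at most $4/q$.

Where $\varrho^\sigma\ge8/q$, the integrand is therefore at most $Cq^{-1}(\varrho^\sigma)^{-m-1}$. By \eqref{fol} and $|J|\le Cq$, this region contributes at most
\[
C\int_{\bar y+|\varphi|\ge8/q}(\bar y+|\varphi|)^{-m-1}d\varphi\,.
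\]
This is bounded by $CL$ if $m=1$, and by $C/\bar y$ if $m=2$.

Where $\varrho^\sigma<8/q$, we bound the two values of $f$ separately. By \eqref{fol}, the second one contributes at most $Cq\int_{|\varphi|<8/q}(\bar y+|\varphi|)^{-m}d\varphi$. This is bounded by $C$ if $m=1$, and by $C/\bar y$ if $m=2$.

For the first value, note that $|\varphi^0(t)|<9/q$ in this region. The line $\varphi^0$ has bounded slope and meets the circle $\psi_1=0$ at $q$ equally spaced points. Only a bounded number of them lie within $C/q$ of the origin. Hence the times in question are covered by a bounded number of unit intervals, and \eqref{pass} applies. $\square$

\begin{lemma}[Step Lemma]\label{step}
Let $\bar a=a(s)$ be at distance at least $c$ from the boundary of ${\mathbb I}\times{\mathbb Y}$, and let $\bar y\ge\mu t_0/2$. Then the solution exists on the window $J$, it satisfies $y\ge\bar y/2$ there, and
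\begin{equation}\label{abs}
\sup_J|a-\bar a|+\mu\int_J\varrho^{-2}dt\le C\mu\Big(\frac1{\bar y}+qL\Big)=o(Q^{-2})\,.
\end{equation}
Moreover, if $f(\bar a,\cdot)$ has zero mean, then along the solution
\begin{equation}\label{canc}
\Big|\int_Jf\,dt\Big|\le CL\quad\text{for }f\in{\cal S}_1\,,\qquad\Big|\int_Jf\,dt\Big|\le\frac C{\bar y}\quad\text{for }f\in{\cal S}_2\,.
\end{equation}
\end{lemma}

\pf Let $J'$ be the largest initial subinterval of $J$ on which the solution exists, $y\ge\bar y/2$, and $|a-\bar a|+|\varphi-\varphi^0|\le3/q$. Apply Lemma \ref{quad} with $b=\bar y/2$ to $f=\varrho^{-2}$, whose mean at $\bar a$ is at most $CL$. With \eqref{fol}, this gives $\int_{J'}\varrho^{-2}dt\le C(1/\bar y+qL)$. Since $|\dot a|\le C\mu\varrho^{-2}$, the inequality in \eqref{abs} holds on $J'$. Its right side is at most $C(1/t_0+\mu QL)=o(Q^{-2})$.

By \eqref{pass}, (A1), (A2) and \eqref{dir}, we also have on $J'$
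\[
|y-\bar y|\le C\mu qL=o(\bar y)\,,\qquad
|\varphi-\varphi^0|\le\frac1Q+Cq\cdot o(Q^{-2})+C\mu qL=\frac{1+o(1)}Q\,.
\]
So the inequalities which define $J'$ are strict, the solution stays away from the boundary, and $J'=J$. Now \eqref{canc} follows from Lemma \ref{quad} and \eqref{fol}. $\square$

\medskip
The Step Lemma contains no condition on the frequencies. The regular part of the perturbation is treated in the classical way.

\begin{lemma}\label{reg}
Let $\omega^c$ satisfy {\rm(N2)}. Suppose that, on a time interval of length at most $C/\mu$, one has $|\omega-\omega^c|\le2L^2/Q$ and $\mu\int\varrho^{-2}dt\le L^2$. Then, for $f\in{\cal R}$ and small $\mu$, on this interval
\[
\Big|\mu\int f\,dt\Big|\le\mu^{\frac23+7\varepsilon}=\mu^{3\varepsilon}\cdot\mu t_0\,.
\]
\end{lemma}

\pf The Fourier modes of $f$ with $|k|>q_*$ have a sum smaller than any power of $\mu$. Each remaining $k$ has one or two nonzero entries. Since $L^2/Q=o(\eta)$, condition (N2) gives $|k\cdot\omega|\ge c\eta$. Hence the function
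\[
\chi=\sum_{0<|k|\le q_*}\frac{f_k(a)}{2\pi{\rm i}\,k\cdot\omega(I)}\,e^{2\pi{\rm i}k\cdot\psi}
\]
and its first derivatives are $O(\eta^{-2})$ along the solution. Its time derivative equals the truncation of $f$, up to $O(\eta^{-2}\mu\varrho^{-2})$. Therefore $|\mu\int f\,dt|\le C\mu\eta^{-2}L^2=CL^2\mu^{\frac23+8\varepsilon}$. $\square$

\subsection{Proof of the Stability Theorem}

\paragraph{\it Step 1. The interval $[h,t_0]$}
Here $y$ is too small to be useful, and (N1) keeps the solution away from the singularity.

Write $\omega_1^ct=k+u$, with $k$ an integer and $|u|\le1/2$. Then $|\varphi^c(t)|\ge c(|u|+\|k\alpha^c\|)$. If $k=0$, we have $u\ge ch$. By (N1), the points $k\alpha^c$ with $0\le k\le Ct_0$ are $h$--separated modulo $1$. Consequently, on $[h,t_0]$,
\[
|\varphi^c|\ge ch\,,\qquad\int_h^{t_0}|\varphi^c|^{-2}dt\le\frac Ch+\sum_{1\le k\le Ct_0}\frac C{\|k\alpha^c\|}\le\frac{CL}h\,.
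\]
As long as $|\varphi-\varphi^c|\le h/L$, we have $\varrho\ge|\varphi^c|/2\ge ch$. Then \eqref{X} and \eqref{ic} give
\begin{equation}\label{first}
|I-I_c|+\mu\int\varrho^{-2}dt\le CL\mu^{2/3}\,,\qquad|y|+|\varphi-\varphi^c|\le Ct_0L\mu^{2/3}=o(h/L)\,.
\end{equation}
By continuity, \eqref{first} holds on all of $[h,t_0]$.

Next we compute $y(t_0)$. Take $\bar a=(I_c,0)$ and $p/q$ as in \eqref{dir}. Since $1/Q<\eta$, condition (N2) gives $q>q_*$. Divide $[h,t_0]$ into consecutive windows of length $q/\omega_1^c$ and a shorter remainder. By \eqref{first} and \eqref{dir}, Lemma \ref{quad} applies on each window. As $P_2^{\rm s}(\bar a,\cdot)$ has zero mean, the integral of $P_2^{\rm s}$ over a window is $O(L)$. Over the remainder it is $O(QL)$, by \eqref{pass}. Using Lemma \ref{reg} for $P_2^{\rm r}$, we obtain
\begin{equation}\label{y0}
|y(t_0)-\mu t_0|\le C\mu L\Big(\frac{t_0}{q_*}+Q\Big)+\mu^{3\varepsilon}\mu t_0\le2\mu^{3\varepsilon}\mu t_0\,.
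\end{equation}

\paragraph{\it Step 2. The iteration}
Given $t_i$, choose $p_i/q_i$ as in \eqref{dir} for $\bar I=I(t_i)$, and let $[t_i,t_{i+1}]$ be the associated window. We assume inductively that $t_j\le T/\mu$ and that, at each of the times $t=t_0,\dots,t_j$,
\begin{equation}\label{ind}
|I-I_c|\le\frac{L^2}{q_*}\,,\qquad|y-\mu t|\le\frac{\mu t}L\,,\qquad|\omega-\omega^c|\le\frac{L^2}Q\,.
\end{equation}
For $j=0$ this follows from Step 1. We shall prove stronger bounds at $t_{j+1}$, with constants independent of $j$.

The Step Lemma applies to the windows $0,\dots,j$. In particular, $|\omega-\omega^c|\le2L^2/Q=o(\eta)$ on $[h,t_{j+1}]$. By (N2) and \eqref{dir}, all $q_i$ exceed $q_*$. The length of the $i$--th window is comparable to $q_i$, and is much smaller than $t_i$. Comparison with $\int dt/t$ gives
\begin{equation}\label{sum}
\sum_{i\le j}\frac{q_i}{t_i}\le CL\,,\qquad\text{hence}\qquad\sum_{i\le j}\frac1{t_i}\le\frac{CL}{q_*}\,.
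\end{equation}
Since $\mu/y(t_i)\le2/t_i$, summing \eqref{abs} yields $\mu\int_{t_0}^{t_{j+1}}\varrho^{-2}dt\le CL$. Thus Lemma \ref{reg} applies on every subinterval of $[t_0,t_{j+1}]$.

We use it for $P_1^{\rm r}$ and $P_2^{\rm r}$, and we sum \eqref{canc} for $P_1^{\rm s}$ and $P_2^{\rm s}$. There are at most $Ct_{j+1}/q_*$ windows. With \eqref{first} and \eqref{y0}, we find
\begin{equation}\label{Iy}
|I(t_{j+1})-I_c|\le\frac{CL}{q_*}\,,\qquad|y(t_{j+1})-\mu t_{j+1}|\le\frac{CL}{q_*}\,\mu t_{j+1}+3\mu^{3\varepsilon}\mu t_0\,.
\end{equation}
These imply the first two inequalities in \eqref{ind}.

\paragraph{\it Step 3. The frequencies}
The bound \eqref{Iy} is too weak for the third inequality. To improve it, we observe that $\alpha$ moves by very small increments. It cannot travel far without visiting many values at which the windows are long, and there it moves slowly.

Put
\[
\beta_i=\alpha(I(t_0))+\mu\int_{t_0}^{t_i}\partial_I\alpha\cdot P_1^{\rm s}\,dt\,,\qquad0\le i\le j+1\,.
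\]
The integrand belongs to ${\cal S}_2$ and has zero mean, while $\partial_I\alpha\cdot P_1^{\rm r}\in{\cal R}$. By \eqref{canc} and Lemma \ref{reg},
\begin{equation}\label{beta}
|\beta_{i+1}-\beta_i|\le\frac C{t_i}=o(Q^{-2})\,,\qquad|\beta_i-\alpha(I(t_i))|=o(Q^{-2})\,.
\end{equation}
Let $B_i$ be the segment with endpoints $\beta_i,\beta_{i+1}$. The union $B=B_0\cup\dots\cup B_j$ is an interval.

By \eqref{sum} and \eqref{beta}, the segments with $q_i>Q/8$ have total length at most $CL/Q$. Each of the other segments lies within $2/(q_iQ)$ of $p_i/q_i$, by \eqref{dir} and \eqref{beta}. For a given $q$, at most $q|B|+2$ intervals of radius $2/(qQ)$ centred at fractions $p/q$ can meet $B$. Hence
\[
|B|\le\frac{CL}Q+\sum_{q\le Q/8}(q|B|+2)\frac4{qQ}\le\frac{|B|}2+\frac{CL}Q\,.
\]
So $|B|\le CL/Q$, and therefore $|\alpha(I(t_{j+1}))-\alpha^c|\le CL/Q$.

By (A3) and Lemma \ref{reg}, the frequencies $\omega_3,\dots,\omega_n$ change by at most $\mu^{2/3}$ between $t_0$ and $t_{j+1}$. At both times $\mu/\varrho\le C/t_0$, so $E$ changes by at most $C/t_0$. The identity
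\[
\omega_1^{2/3}\big(m_1+m_2\alpha^{2/3}\big)=E-\sum_{k\ge3}m_k\omega_k^{2/3}
\]
now gives $|\omega(I(t_{j+1}))-\omega^c|\le CL/Q$, which closes the induction. Inside each window, \eqref{abs} extends the bounds to all times. $\square$

\section{Geometric tools}

\subsection{The secular field near a crossing}

\begin{lemma}\label{kink}
Suppose that at $a_0\in{\mathbb A}$ the ellipses have finitely many pairwise intersections, each with distinct tangent lines. To each intersection $\nu$ there correspond analytic functions $d_\nu$, $A_\nu$ near $a_0$, with $\nabla d_\nu\ne0$ and $A_\nu\ne0$, such that near $a_0$
\[
\Sigma=\bigcup_\nu\{d_\nu=0\}\,,\qquad\overline H_1=A+\sum_\nu A_\nu|d_\nu|\,,\qquad\text{with $A$ analytic}\,.
\]
\end{lemma}

\pf Consider an intersection of the ellipses $1$ and $2$, and let $\Delta=x_1-x_2$. As a function of the two anomalies, $|\Delta|^2$ has a nondegenerate local minimum, which depends analytically on $a$. At this minimum $\Delta$ is orthogonal to both tangents, so
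\[
\Delta=d(a)\,\frac{v_1\times v_2}{|v_1\times v_2|}
\]
with $d$ analytic. The intersection persists exactly when $d=0$. The map $\Delta$ is a submersion on ${\mathbb P}$, and its derivatives along the anomalies span only the plane of $v_1,v_2$. Hence $\nabla d(a_0)\ne0$.

By the analytic Morse lemma with parameters, $|\Delta|^2=d^2+|u|^2$ in suitable local coordinates $u$ on $\T^2$. The mean of their Jacobian over the circles $|u|={\rm const}$ has the form $k(|u|^2,a)$, with $k$ analytic and positive. The contribution of a small disc $|u|<\rho$ to the mean of $1/|\Delta|$ is thus
\[
2\pi\int_{|d|}^{\sqrt{\rho^2+d^2}}k(s^2-d^2,a)\,ds
=2\pi\int_0^{\sqrt{\rho^2+d^2}}k(s^2-d^2,a)\,ds-2\pi|d|\int_0^1k\big((s^2-1)d^2,a\big)\,ds\,.
\]
Both integrals on the right are analytic in $a$, and the last one is positive. The integral over the complement of all such discs is analytic, because the integrand and the boundary depend analytically on $a$. $\square$

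\medskip
At a simple crossing there is a single function $d$. Replacing $|d|$ by $\pm d$ extends $\overline H_1$, and hence $S$, from the side $\pm d>0$. Both extensions preserve the $\omega_i$, which Poisson--commute with all functions on ${\mathbb A}$. Since $\{d,d\}=0$, the normal component $Sd$ on $\Sigma$ is the same for both. We call the crossing {\it transversal} if $Sd\ne0$.

\begin{proposition}\label{trans}
Transversal simple crossings exist for all $n\ge2$ and all positive masses. If $n=2$, they are dense in $\Sigma$.
\end{proposition}

\pf Choose $a_0$ as follows. The ellipses $1$ and $2$ are horizontal and equally oriented. They cross transversally at exactly two points $\xi,\xi'$, with $\xi\times\xi'\ne0$. For example, take the unit circle and an ellipse with semi--major axis $1$ and eccentricity $1/2$. No other pair of ellipses meets.

Let $d,d'$ be the functions given by Lemma \ref{kink}. To first order at $a_0$, the function $d$ is the difference between the heights of the two orbital planes above $\xi$. So, up to sign and to second order terms,
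\[
d=\xi\cdot\Big(\frac{c_1}{|c_1|}-\frac{c_2}{|c_2|}\Big)\,,
\]
and similarly for $d'$ with $\xi'$. The commutation rules of the angular momenta give
\[
\{d,d'\}(a_0)=\pm|\xi\times\xi'|\Big(\frac1{m_1|c_1|}+\frac1{m_2|c_2|}\Big)\ne0\,.
\]
In particular $d,d'$ are independent, and the points with $d=0$, $d'\ne0$ are simple crossings. By Lemma \ref{kink}, the limits of $Sd$ at $a_0$ along these points, for $d'>0$ and for $d'<0$, differ by a nonzero multiple of $\{d,d'\}$. So at least one limit is nonzero, which proves existence.

Now let $n=2$, and consider a crossing at the point $x$ with velocities $v_1,v_2$. If $x,v_1,v_2$ are dependent, the ellipses are coplanar. They are then tangent or meet again, so the crossing is not simple. If they are independent, a second common point can only lie on the ray opposite to $x$. The $i$--th ellipse meets this ray at the distance $r_i$ given by $1/|x|+1/r_i=2/|c_i|^2$. Hence the crossing is simple exactly when
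\begin{equation}\label{simple}
\det(x,v_1,v_2)\ne0\,,\qquad|c_1|-|c_2|\ne0\,.
\end{equation}
Thus simple crossings are dense in $\Sigma$. They form four connected components, labelled by the two signs in \eqref{simple}.

In the construction above $|c_1|\ne|c_2|$, and the two ellipses may be interchanged. A reflection of space reverses the determinant and preserves transversality. So each component contains a transversal crossing. By analyticity, transversal crossings are dense in it. $\square$

\subsection{Driven coordinates}\label{coord}

Fix $a_*\in\U$, and number the planets so that its secular orbit ends at a crossing of the ellipses $1$ and $2$. Let $I\in{\mathbb I}$ be coordinates on $\Sigma$, centred at that crossing. Extend $S$ across $\Sigma$ from the side of arrival, and give the coordinates $(I,y)$ to the point reached from $I$ after the secular time $-y$.

Take $y_+$ slightly larger than $\tau(a_*)$, and ${\mathbb I}$ and $y_-$ small. By transversality we get a flow box ${\mathbb I}\times{\mathbb Y}$ around the secular arc, which meets $\Sigma$ only at $y=0$. Its points with $y>0$ belong to $\U$ and have $\tau=y$. In particular, $\U$ is open.

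In the box, $\omega$ depends only on $I$. The map $I\mapsto\omega(I)$ is a submersion, because one can rescale each $v_i$ separately without losing the condition $x_1=x_2$.

Over the box the bundle $\pi$ is trivial. Let $\psi_i$ be minus the mean anomaly of the $i$--th planet, in units of a full turn, counted from a smooth section. Choose the section so that, for $y=0$, both planets $1$ and $2$ are at the crossing point when $\varphi=0$. Then
\begin{equation}\label{C}
\{x_1=x_2\}=\{\varrho=0\}\,,\qquad c\varrho\le|x_1-x_2|\le C\varrho\,.
\end{equation}

\begin{proposition}\label{form}
In the coordinates $(I,y,\psi)$, and in reversed time, the equations \eqref{newton} have the form \eqref{X} and satisfy {\rm(A1)--(A3)}.
\end{proposition}

\pf For $y>0$, the mean of the reversed equations for $(I,y)$ is $-\mu S=\mu\partial_y$. This gives \eqref{X}, with $P_1,P_2$ of zero mean for $y>0$.

Split the reversed Hamiltonian field of $H_1$ as $X^{\rm s}+X^{\rm r}$, where $X^{\rm s}$ comes from $-m_1m_2/|x_1-x_2|$. The field $X^{\rm r}$ is smooth over the box. Its $(I,y)$--components are sums of terms which involve at most two angles. Subtracting their means defines $P_1^{\rm r},P_2^{\rm r}\in{\cal R}$. Then $P_1^{\rm s},P_2^{\rm s}$ differ from $X^{\rm s}I$, $X^{\rm s}y$ by smooth functions of $a$, and have zero mean for $y>0$.

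For a smooth function $u$ we have, with $\Delta=x_1-x_2$,
\[
X^{\rm s}u=\frac{\Delta}{|\Delta|^3}\cdot\big(m_2\partial_{v_1}u-m_1\partial_{v_2}u\big)\,.
\]
By \eqref{C}, this is $O(\varrho^{-2})$ and its gradient is $O(\varrho^{-3})$. The fields $\partial_{v_i}$ are tangent to $\{\Delta=0\}$. So if $u$ is constant on that set, the bracket vanishes there, and both bounds gain a factor $\varrho$. This applies to $u=y,\psi_1,\psi_2$, and proves (A1) and (A2).

For $j\ge3$, the function $\omega_j$ depends only on $(x_j,v_j)$, so $X^{\rm s}\omega_j=0$. Finally, $H_0$ is a nonzero constant multiple of $E$, and $|H_1|\le C/\varrho$. This proves (A3). $\square$

\subsection{Leaving the collision}

We recall a consequence of the Kustaanheimo--Stiefel regularisation \cite{SS}. Put $\kappa=\mu(m_1+m_2)$ and $r=|\Delta|$. Let $\zeta$ collect the position and velocity of the centre of mass of the planets $1,2$, and the positions and velocities of the other planets. At a binary collision of $1$ and $2$, the variable $\zeta$, the direction of $v_1-v_2$ and the relative energy ${\cal E}=\frac12|v_1-v_2|^2-\kappa/r$ have limits. Moreover $\Delta\times\dot\Delta\to0$ and $|\dot r|\to\infty$. Conversely, all values of these limits for which no other bodies coincide are attained by a collision solution.

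Suppose the limit ${\cal E}_0$ of the relative energy is positive. We call {\it datum} of the collision the point $z_c$ with $\Delta=0$, with the limit value of $\zeta$, and with $v_1-v_2$ of the limit direction and of length $\sqrt{2{\cal E}_0}$. In the box of Section \ref{coord} we have $v_1\ne v_2$ on $\{\varrho=0\}$. So every point of this set is the datum of a collision solution.

\begin{lemma}\label{eject}
Consider a collision solution with datum $z_c=(I_c,0,\psi_c)\in\{\varrho=0\}$, and let $t$ be the time left before the collision. For small $\mu$, the solution exists for $0<t\le h$ and satisfies \eqref{ic}, with $C_0$ independent of $z_c$ and $\mu$.
\end{lemma}

\pf Dots denote derivatives in $t$. Let $w$ be the value of $v_2-v_1$ at $z_c$, and put $e=\Delta/r$ and $G=\Delta\times\dot\Delta$. Then $e(0)=w/|w|$ and $G(0)=0$. While $r$ and $t$ are below a small constant,
\[
\ddot\Delta=-\kappa\Delta/r^3+F\,,\quad|F|\le Cr\,,\qquad\dot\zeta=Z(\zeta,\Delta)+O(\mu)\,,
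\]
where $Z$ is smooth and independent of $\mu$. The bound on $F$ holds because $F$ is the difference of the values of a smooth force at $x_1$ and $x_2$.

As long as $\dot r\ge|w|/2$, integration of $\dot G=\Delta\times F$ and $\dot{\cal E}=F\cdot\dot\Delta$ gives $|G|\le Cr^3$ and $|{\cal E}-{\cal E}_0|\le Cr^2$. Therefore
\[
|\dot e|\le Cr\,,\qquad\dot r^2=|w|^2+2\kappa/r+O(r^2)\,.
\]
So the inequality $\dot r\ge|w|/2$ persists, and $r\ge ct$. Put $g(t)=\min\{\mu/t,\sqrt{\mu/t}\}$, so that $\int_0^hg\le C\mu L$. For $t\le h$ we obtain first $r\le Ch$, and then
\[
|\dot\Delta-w|\le C(g(t)+h^2)\,,\qquad|\Delta-wt|\le C\mu L\,.
\]
The Keplerian motion $z^0(t)=(I_c,0,\psi_c+\omega^ct)$ satisfies the same two bounds, without $g$. By Gronwall's inequality, the variables $\zeta$ of the two motions differ by $O(\mu L)$. At $t=h$ we thus have $|z-z^0|\le C\mu^{2/3}$ and $|\Delta-\Delta^0|\le C\mu L$. This gives the first inequality in \eqref{ic}.

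Since $y$ vanishes on $\{\Delta=0\}$, we can write $y=M(z)\cdot\Delta$ with $M$ smooth. As $y(z^0)=0$, we get $|y(h)|\le C(|\Delta-\Delta^0|+h|z-z^0|)\le C\mu L$. $\square$

\section{Proof of Theorem B}

\paragraph{\it Step 1. The set $\U$}
Openness was proved in Section \ref{coord}. Every transversal simple crossing is reached from one side by a secular orbit, so it lies in the closure of $\U$. Part (i) now follows from Proposition \ref{trans}.

\paragraph{\it Step 2. Choice of the collision}
By compactness, it is enough to prove (ii) for points $z=(I_z,y_z,\psi_z)$ with $\pi z$ in a small neighbourhood of a given $a_*\in\U$. We use the coordinates of Section \ref{coord}, and fix $T$ with $\tau(a_*)<T<y_+$. Choose $\varepsilon<1/100$ so that $\theta<\frac1{6n}-4\varepsilon$, and put
\[
K=\mu^{-\frac1{6n}+3\varepsilon}\le q_*\,,\qquad\gamma=K\eta\,,\qquad\rho=\frac{\mu^{-\varepsilon}}K\,,\qquad W=\frac{\mu^{-\varepsilon}}\gamma\,.
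\]
We claim that the ball of radius $1/K$ about $\omega(I_z)$ contains an admissible vector $\omega^c$ with
\begin{equation}\label{N3}
|k\cdot\omega^c|\ge\gamma\qquad\text{for all }k\in{\mathbb Z}^n\,,\ 0<|k|\le K\,.
\end{equation}
If \eqref{N3} fails for some $k$ at some point of the ball, then $|k\cdot\omega(I_z)|\le2$. There are $O(R^{n-1})$ such $k$ with $|k|\le R$. Each removes a part of the ball of relative measure $O(K\gamma/|k|)$. Summing over dyadic values of $R$, we find a total of
\[
O(LK^{n-1}\gamma)=O(L\mu^{(3n-4)\varepsilon})=o(1)\,.
\]
With Lemma \ref{meas}, this proves the claim.

Since $\omega$ is a submersion, $\omega^c=\omega(I_c)$ for some $I_c$ with $|I_c-I_z|\le C/K$. Take a collision solution with datum $(I_c,0,0)$. By Proposition \ref{form} and Lemma \ref{eject}, Theorem \ref{stab} applies to it. It can therefore be continued into the past for the time $T/\mu$, with no other collision.

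\paragraph{\it Step 3. Adjusting the anomalies}
Let $t_z=y_z/\mu$. For $t_z\le t\le t_z+W$, Theorem \ref{stab} gives
\[
|I(t)-I_z|+|y(t)-y_z|\le C\Big(\frac1K+\frac L{q_*}+\mu W\Big)\le C\rho\,.
\]
On this interval $y\ge c$, so $P_3$ is bounded, and
\[
|\psi(t)-\psi(t_z)-(t-t_z)\omega^c|\le CW\Big(\frac LQ+\mu\Big)\le\frac{CL}K\le\rho\,.
\]
It remains to see that the linear motion passes within $\rho$ of $\psi_z$. Let $b\ge0$ be a standard bump function on $\T^n$, with integral $1$ and support in the ball of radius $\rho$ about $\psi_z$. Let $\chi\ge0$ be a fixed smooth function with integral $1$ and support in $[0,1]$. Expanding $b$ in Fourier series, we get, for every large $m$,
\[
\Big|\int\chi(s)\,b\big(\psi(t_z)+sW\omega^c\big)\,ds-1\Big|\le C_m\sum_{k\ne0}(1+\rho|k|)^{-m}(1+W|k\cdot\omega^c|)^{-m}\,.
\]
If $|k|\le K$, then $W|k\cdot\omega^c|\ge\mu^{-\varepsilon}$ by \eqref{N3}. If $|k|>K$, then $\rho|k|\ge\mu^{-\varepsilon}$. So the sum tends to $0$ for $m$ large, and the integral is positive.

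Hence, at some $t_c\in[t_z,t_z+W]$, the solution is at a point $z'$ with $|z'-z|\le C\rho\le\mu^\theta$. In the original direction of time, the solution from $z'$ ends in a collision after the time $t_c$, and $|\mu t_c-\tau(\pi z)|\le\mu W\le\mu^\theta$. This proves (ii).

\paragraph{\it Step 4. Maximality}
By (ii), $\Lambda_T$ contains every $z$ with $\pi z\in\U$ and $\tau(\pi z)<T$. The sets $\Sigma$ and $\U\cap\{\tau=T\}$ are null. So is $\{\tau<\infty\}\setminus\U$, by Proposition \ref{null} below. It is therefore enough to show that $z\notin\Lambda_T$ when $\tau(\pi z)>T$ and all frequency ratios at $z$ satisfy $|\omega_j/\omega_i-p/q|\ge cq^{-3}$ for some $c>0$. The last condition holds almost everywhere.

This is ordinary averaging. Fix a compact neighbourhood of the secular arc over $[0,T]$, disjoint from $\Sigma$, and a large integer $M$. Follow the solution from a point $z'$ near $z$, for $t\le T/\mu$, as long as its ellipses stay in this neighbourhood and $|\omega-\omega(z)|\le M^{-4}$. The divisors $k\cdot\omega$, with $0<|k|\le M$ and at most two nonzero entries, then stay away from zero.

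The integration by parts of Lemma \ref{reg}, with cut--off $M$, bounds the integral of the oscillating terms in the equations for the ellipses by $C_M\mu+CM^{-5}$. By Gronwall's inequality, the ellipses stay within $C(|z'-z|+C_M\mu+M^{-5})$ of the secular orbit of $\pi z$. Take $M$ large, and then $|z'-z|$ and $\mu$ small. Both conditions then persist up to the time $T/\mu$, and no collision occurs. $\square$

\appendix
\section{Secular orbits with finite lifetime}

\begin{proposition}\label{null}
Almost every $a\in{\mathbb A}\setminus\Sigma$ with $\tau(a)<\infty$ belongs to $\U$.
\end{proposition}

\pf We may confine the semi--major axes to a compact range. Let $\lambda$ be the invariant measure on ${\mathbb A}$. The mean of the kinetic term in $H_1$ depends only on the Keplerian energies, so this term does not contribute to $S$.

We use an argument of Aizenman \cite{Ai}. Let $u\ge0$ be Lipschitz and $\Omega\subset{\mathbb A}$ measurable, and suppose that
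\begin{equation}\label{aiz}
\int_{\Omega\cap\{u<\delta\}}|Su|\,d\lambda=o(\delta)\qquad\text{as }\delta\to0\,.
\end{equation}
Let $V$ be the set of points with $u\ge\delta_0>0$ and $\tau\le T$, whose orbit stays in $\Omega$ and has $\inf u=0$. For $\delta<\delta_0$, the variation of $u$ along such an orbit inside $\{u<\delta\}$ is at least $\delta$. By invariance of $\lambda$, the number $\delta\lambda(V)$ is at most $T$ times the integral in \eqref{aiz}. Hence $\lambda(V)=0$.

\paragraph{\it Degenerate ellipses}
Take $u=|c_i|$, with no further restriction on $\Omega$. Then $|Su|$ is bounded by the mean of $C\sum_{j\ne i}|x_i-x_j|^{-2}$. For fixed $x_j$, the allowed $v_j$ have volume $O(|x_j|^{-1/2})$. So the integral of $|x_i-x_j|^{-2}$ over $(x_j,v_j)$ is bounded uniformly in $x_i$. In Delaunay coordinates one sees that $\lambda\{|c_i|<\delta\}=O(\delta^2)$. Thus \eqref{aiz} holds, and almost every orbit with finite lifetime stays in a compact subset of ${\mathbb A}$.

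\paragraph{\it Non--simple crossings}
Let $\Omega$ be compact. Let ${\mathbb B}$ be the set of non--simple crossings in a compact semialgebraic neighbourhood of $\Omega$. It is compact and semialgebraic. Put ${\cal Z}=\pi^{-1}({\mathbb B})$, ${\cal C}_{ij}=\{x_i=x_j\}$ and $u={\rm dist}(\cdot,{\mathbb B})$.

The set ${\cal Z}\cap{\cal C}_{ij}$ is nowhere dense in ${\cal C}_{ij}$. Indeed, a small change of $v_i,v_j$ ensures \eqref{simple} for this pair. The other ellipses can then be tilted and dilated slightly, one after another, so that they meet no other ellipse. Hence $\dim({\cal Z}\cap{\cal C}_{ij})\le6n-4$. This set is invariant under the anomalies of the other $n-2$ planets, so $\dim{\mathbb B}\le5n-2$, and ${\cal Z}$ has codimension at least $2$.

By \cite{Wo}, applied to the Zariski closure of ${\cal Z}$, the $\delta$--neighbourhood of ${\cal Z}$ meets any ball of radius $\rho\ge\delta$ in a set of volume at most $C\rho^{6n-2}\delta^2$.

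On $\Omega$, $|S|$ is bounded by the mean of $C\sum_{i<j}|x_i-x_j|^{-2}$. So we must integrate $|x_i-x_j|^{-2}$ over the $C\delta$--neighbourhood of ${\cal Z}$. Its part where $\rho/2\le|x_i-x_j|\le\rho$ is covered by $\epsilon(\rho,\delta)\rho^{3-6n}$ balls of radius $\rho$. Here $\epsilon$ is bounded, and tends to $0$ as $\rho,\delta\to0$, because ${\cal Z}\cap{\cal C}_{ij}$ is a compact null subset of ${\cal C}_{ij}$. This part contributes at most
\[
C\,\epsilon(\rho,\delta)\min\{\rho,\ \delta^2/\rho\}\,.
\]
The sum over dyadic values of $\rho$ is $o(\delta)$, which is \eqref{aiz}.

\paragraph{\it Tangential arrivals}
Almost every orbit with finite lifetime thus stays in a compact set which contains no non--simple crossing. There $S$ is bounded, by Lemma \ref{kink}. So the orbit converges, and its limit is a simple crossing. Near that crossing, consider the map $\Sigma\times\R\to{\mathbb A}$ given by the flow of the one--sided extension of $S$. The points which arrive tangentially are critical values of this map. They form a null set by Sard's theorem, and so do their backward orbits. $\square$

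\end{document}
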